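# Nochka weights for Chow forms and the sharp subspace theorem for points of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the subspace theorem and the second main theorem with Nochka's optimal constant $2m-n+1$ for hypersurfaces, and for closed subschemes, in $m$-subgeneral position on an arbitrary projective variety of dimension $n$. We deduce the arithmetic analogue of the Eremenko–Sodin theorem, and the optimal constant $2\delta n$ for approximation to hypersurfaces in general position in $\mathbb P^n$ by points of degree at most $\delta$. The proof combines an incremental estimate for Chow weights with a merging argument.

## 1. Introduction

Varieties are geometrically integral, and $\dim\varnothing=-1$. Let $X$ be a projective variety of dimension $n\ge1$, and let $m\ge n$. Proper closed subschemes $Y_1,\dots,Y_q$ of $X$ are in *$m$-subgeneral position* if
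$$\dim\bigcap_{i\in I}Y_i\le m-|I|\qquad\text{whenever }|I|\le m+1 .$$
For $q>m$ hypersurface sections, this says that no $m+1$ of them meet on $X$. The case $m=n$ is general position.

For an ample divisor $A$, the Seshadri constant $\epsilon_Y(A)$ is the supremum of those $\gamma$ for which $\pi^*A-\gamma E$ is nef. Here $\pi$ is the blow-up along $Y$ and $E$ is its exceptional divisor. A hypersurface section of degree $d$ has $\epsilon_Y(\mathcal O(1))=1/d$. We write $h_A$ for the absolute logarithmic height and $m_{Y,S}$ for the proximity function.

### Previous results

**Subgeneral position.** For hyperplanes of $\mathbb P^n$ in $m$-subgeneral position, Nochka [No] proved the second main theorem with the optimal constant $2m-n+1$. Ru and Wong [RW] proved its arithmetic counterpart. The same constant has been expected for hypersurfaces; see [HL, DQ]. The best known results are the following.

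- On arbitrary $X$, Quang obtained $(m-n+1)(n+1)$, and more generally $\Delta(n+1)$, where $\Delta$ is his distributive constant [Q1, Q2].
- Heier and Levin [HL] obtained $\frac32(2m-n+1)$ under a Bézout hypothesis, which holds on $\mathbb P^n$ but can fail on its subvarieties. They obtained $2m-n+1$ on $\mathbb P^n$ for $n\le3$.
- Dethloff, Tan and Thai [DTT] obtained $2m-n+1$ for holomorphic curves under an extra hypothesis that makes codimension a matroid rank function.
- Under a weak Bézout hypothesis, Dethloff and Quang [DQ] recently obtained a truncated second main theorem with constant about $(m-n+2)(n+2)/2$.

**Points of bounded degree.** Eremenko and Sodin [ES] used potential theory to prove a second main theorem with constant $2n$ for nonconstant curves and hypersurfaces in general position in $\mathbb P^n$. Its arithmetic analogue asks for the constant $2n$ outside a finite set.

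For hyperplanes and points of degree at most $\delta$, Ru conjectured the constant $2\delta n$ outside a finite set ([R2, Conjecture 4.4, $l=1$]; see also [Le, Conjecture 7.1(b)]). This is known for $n=1$ (Wirsing), for $\delta=1$ [RW], and for $n=\delta=2$ [Le]. Levin's general bound [Le] is quadratic in $\delta n$.

The preprint [Z] announces Ru's conjecture. The derivation displayed in its §1.3.1 passes through the bound $2m$ for rational points and *place-dependent* targets in $m$-subgeneral position. That bound is false for $m\ge4$; see §6(c). We make no use of [Z].

### New results

**Theorem A.** *Let $X$ be a projective variety of dimension $n$ over a number field $k$, let $A$ be ample, and let $S$ be a finite set of places of $k$. Let $Y_1,\dots,Y_q$ be nonempty closed subschemes over $k$ in $m$-subgeneral position. Let $\delta\ge1$, $1\le l\le n$ and $\varepsilon>0$. There is a closed set $Z\subset X$ with $\dim Z<l$ such that*
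$$\sum_{i=1}^q\epsilon_{Y_i}(A)\,m_{Y_i,S}(P)\le(2\delta m-l+1+\varepsilon)\,h_A(P)$$
*for all $P\in X(\bar k)\setminus(Z\cup\bigcup Y_i)$ with $[k(P):k]\le\delta$.*

Taking $\delta=1$ and $l=n$ gives Nochka's constant on every projective variety. This removes both the factor $3/2$ and the Bézout hypothesis from [HL]. Taking $l=1$ gives the following statement, which contains Ru's conjecture and the arithmetic Eremenko–Sodin theorem.

**Corollary.** *Let $D_1,\dots,D_q\subset\mathbb P^n$ be hypersurfaces over $k$ in general position. All but finitely many $P\notin\bigcup D_i$ of degree at most $\delta$ over $k$ satisfy*
$$\sum_i\frac{m_{D_i,S}(P)}{\deg D_i}\le(2\delta n+\varepsilon)h(P).$$

The constant in Theorem A is optimal when $\delta=1$ and when $l=1$; see §6.

In the analytic statements, $\|$ means "for all $r>1$ outside a set of finite measure".

**Theorem B.** *Let $X$ be a complex projective variety of dimension $n$, and let $f:\mathbb C\to X$ be holomorphic with Zariski dense image. Put $M=2m-n+1$ and let $0<\varepsilon\le1$.*

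*(a) Suppose $X\subset\mathbb P^N$, and forms $Q_i$ of degrees $d_i$ cut out divisors in $m$-subgeneral position on $X$. Then*
$$\Big\|\quad(q-M-\varepsilon)T_f(r)\le\sum_{i=1}^q\frac1{d_i}N^{[L]}_{Q_i(f)}(r).$$
*One may take $L=D_0\binom{n+s}{n}-1$, where $d=\operatorname{lcm}(d_i)$, $D_0=d^n\deg X$ and $s=\lceil(2n+1)M(2M+3)D_0/\varepsilon\rceil$.*

*(b) For $A$ ample and nonempty closed subschemes $Y_i$ in $m$-subgeneral position,*
$$\Big\|\quad\sum_i\epsilon_{Y_i}(A)\,m_f(r,Y_i)\le(M+\varepsilon)T_{f,A}(r).$$

**Theorem C.** *Let $f:\mathbb C\to X\subset\mathbb P^N$ be nonconstant and holomorphic. Let $Q_1,\dots,Q_q$, with $q>m$, be forms of degrees $d_i$ with $Q_i(f)\not\equiv0$, whose coefficients are meromorphic functions of characteristic $o(T_f(r))$. Suppose that, for generic $z$, no $m+1$ of the $Q_i(z)$ have a common zero on $X$. Let $K_0$ be the field generated over $\mathbb C$ by the coefficients, and put $n_f=\operatorname{trdeg}_{K_0}K_0(f)$. Then $n_f\ge1$, and for every $\varepsilon>0$,*
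$$\Big\|\quad\big(q-(2m-n_f+1)-\varepsilon\big)T_f(r)\le\sum_i\frac1{d_i}N_{Q_i(f)}(r).$$

Here $K_0(f)$ is generated by the ratios of the coordinates of $f$. In particular, the bound $2m$ holds for all slowly moving hypersurfaces. The moving-target theorem of [ES] needs a stronger growth restriction, and the bounds of [YY, Q1, CY] for subgeneral position are larger in general.

### Method

Quang's idea in [Q1] is to order the hypersurfaces by their proximity to a point, and then to compare the size of each initial segment with the codimension of its intersection. This gives a lower bound for a Chow weight.

We prove a related, incremental bound, which removes one layer of a weight vector and keeps the Chow weight of the remainder. Remainders coming from different places can then be added and treated again. This replaces the submodularity of codimension, which underlies Nochka's weights and fails for hypersurfaces.

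The operation of adding two sparse vectors and subtracting a threshold is borrowed from the Misra–Gries algorithm and its mergeable version [MG, A+]. The passage from Chow weights to Diophantine and analytic inequalities follows Evertse–Ferretti [EF], Ru [R3] and [DTT]. The reduction from algebraic to rational points is a form of the symmetric power argument of [Le].

## 2. An incremental estimate for Chow weights

For $c\in\mathbb R^q_{\ge0}$, put
$$|c|=\sum_ic_i,\qquad\|c\|=\max_ic_i,\qquad N_c(x)=\#\{i:c_i>x\}.$$
Let $(c-t)_+$ be the vector with entries $\max(c_i-t,0)$, and let $\mathbf 1_I$ be the indicator vector of $I$. Vectors are compared coordinatewise. Note that
$$|c|-|(c-t)_+|=\int_0^tN_c(x)\,dx .$$

Let $W\subset\mathbb P^{q-1}_{\mathbb C}$ be a variety of dimension $n\ge1$ and degree $D$. Put
$$W_I=W\cap\{y_i=0\text{ for }i\in I\},\qquad\rho(I)=n-\dim W_I .$$

The Chow form $F(U)$ of $W$ is an irreducible polynomial in the entries of an $(n+1)\times q$ matrix $U$. It vanishes exactly when $Uy=0$ for some $y\in W$. It can be written as a form of degree $D$ in the maximal minors of $U$; see [EF] or [Q1, §2].

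To each monomial of $F$, attach the vector $p$ whose $i$-th entry is its degree in column $i$, divided by $D$. These vectors form a finite set $\Pi$, and they satisfy
$$0\le p_i\le1,\qquad|p|=n+1.\tag{1}$$
The Chow weight of $W$, divided by $D$, is
$$e(c)=\max_{p\in\Pi}\,p\cdot c .$$
This function is nondecreasing, positively homogeneous and subadditive.

**Lemma 1.** *Suppose $W_J=\varnothing$, $c\ge0$ and $\operatorname{supp}c\subset J$. Then $e(c)=p\cdot c$ for some $p\in\Pi$ supported in $J$.*

*Proof.* Since $\Pi$ is finite, it suffices to treat $c+\eta\mathbf 1_J$ and let $\eta\downarrow0$. So assume $c_j>0$ for all $j\in J$. Put $g_t=\operatorname{diag}(t^{c_i})$. As $t\to+\infty$,
$$F_t(U):=t^{-De(c)}F(Ug_t)\longrightarrow G(U)$$
locally uniformly, where $G\ne0$ is the sum of the terms of $F$ of maximal weight. We show that $G$ involves only the columns in $J$.

Let $G(U)=0$. Apply Hurwitz's theorem on a line through $U$ on which $G\not\equiv0$. It gives matrices $U_t\to U$ with $F_t(U_t)=0$. Hence there are Euclidean unit vectors $y_t=g_t\xi_t$, with $\xi_t$ in the cone over $W$, such that $U_ty_t=0$.

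Since $W_J=\varnothing$, we have $\max_i|\xi_i|\le C\max_{j\in J}|\xi_j|$ on that cone. Therefore the coordinates of $y_t$ outside $J$ tend to $0$.

Let $U'$ agree with $U$ in the columns in $J$. Then $U'y_t\to0$. The matrices
$$U'_t=U'-(U'y_t)\,\overline{y_t}^{\,T}$$
tend to $U'$ and annihilate $y_t$. Thus $F_t(U'_t)=0$, and so $G(U')=0$.

Consequently, once the columns in $J$ are fixed, $G$ is either identically zero or nowhere zero as a polynomial in the other columns. In both cases it is constant in them. ∎

**Lemma 2.** *If $c\ge0$, $\operatorname{supp}c\subset I$ and $t\ge0$, then*
$$e(c+t\mathbf 1_I)\ge e(c)+t\rho(I).$$

*Proof.* Put $\mu=n+1-\rho(I)$, and choose $\mu$ general linear forms with no common zero on $W_I$. Append them as new coordinates. This embeds $W$ as a variety $W'\subset\mathbb P^{q+\mu-1}$ of degree $D$, with associated data $F',\Pi',e'$.

The polynomial $F'(U,0)$ has the same zero set and degree as $F(U)$, so it is a nonzero constant multiple of $F(U)$. Lemma 1 for $W'$, with $J=\{1,\dots,q\}$, therefore gives $e'(b,0)=e(b)$ for all $b\ge0$.

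Apply Lemma 1 again, with $J$ consisting of $I$ and the $\mu$ new indices. It gives $p\in\Pi'$ supported in $J$ with $p\cdot(c,0)=e(c)$. By (1), $\sum_{i\in I}p_i\ge n+1-\mu=\rho(I)$. Hence
$$e(c+t\mathbf 1_I)\ge p\cdot(c+t\mathbf 1_I,0)\ge e(c)+t\rho(I).\qquad∎$$

Applying Lemma 2 between consecutive values of the coordinates of $c$ gives
$$e(c)\ge e\big((c-t)_+\big)+\int_0^t\rho(\{i:c_i>x\})\,dx.\tag{2}$$
If the sets $I=\{i:c_i>x\}$ satisfy $|I|\le\Delta\rho(I)$, then taking $t=\|c\|$ recovers Quang's estimate $e(c)\ge|c|/\Delta$. We will instead stop at smaller $t$ and keep the first term.

## 3. Nochka weights

In this section assume that
$$q>m,\quad\text{and at most }m\text{ coordinates vanish at any point of }W.\tag{$\mathrm P_m$}$$
Then $\dim W_I\le m-|I|$ for $|I|\le m+1$, since otherwise $m+1-|I|$ further coordinate hyperplanes would meet on $W_I$. In particular $m\ge n$. Put
$$u=m-n,\qquad M=2m-n+1=2u+n+1.$$
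We then have $\rho(I)\ge\min(|I|-u,\,n+1)$ for every $I$.

Call a vector $c\ge0$ *sparse* if it has at most $m+1$ nonzero entries.

**Theorem 3.** *There are numbers $\tau\in[\frac{n+1}M,1]$ and $\omega_1,\dots,\omega_q\in[0,\tau]$ such that*
$$\sum_i(\tau-\omega_i)\le M\tau-(n+1)$$
*and $e(c)\ge\sum_i\omega_ic_i$ for every sparse $c$.*

To prove this, define the *loss* $\Lambda(c)=|c|-e(c)$. It is positively homogeneous and superadditive. By (2),
$$\Lambda(c)\le\Lambda\big((c-t)_+\big)+\int_0^t\max\{u,\,N_c(x)-n-1\}\,dx.\tag{3}$$
For sparse $c$ the integrand equals $u$, so
$$\Lambda(c)\le\Lambda\big((c-t)_+\big)+ut,\qquad\Lambda(c)\le u\|c\|.\tag{4}$$

**Lemma 4 (merging).** *For sparse $b$ and $c$, there exist a sparse $b'$ and a number $t\ge0$ such that*

1. $\Lambda(b)+\Lambda(c)\le\Lambda(b')+2ut$;
2. $|b'|+Mt\le|b|+|c|$;
3. $b'\le(b+c-t)_+$.

*Proof.* Let $\alpha\ge0$ be the least number such that at most $M$ indices satisfy $\max(b_i,c_i)>\alpha$. Put
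$$z=(b-\alpha)_++(c-\alpha)_+ .$$
Then $z$ has at most $M$ nonzero entries, and $z\le(b+c-\alpha)_+$. For $0\le x<\alpha$ we have $N_b(x)+N_c(x)>M$. Together with (4) and superadditivity, this gives
$$|z|+M\alpha\le|b|+|c|,\qquad\Lambda(b)+\Lambda(c)\le\Lambda(z)+2u\alpha.\tag{5}$$

Next let $\beta\ge0$ be the least number such that $b'=(z-\beta)_+$ is sparse. Put
$$\beta'=\frac1M\int_0^\beta N_z(x)\,dx\le\beta .$$
For $0\le x<\beta$ we have $m+1<N_z(x)\le M$, and hence
$$\max\{u,\,N_z(x)-n-1\}=N_z(x)-n-1\le\frac{2u}MN_z(x).$$
Using (3), we obtain
$$|b'|+M\beta'=|z|,\qquad\Lambda(z)\le\Lambda(b')+2u\beta'.\tag{6}$$

Take $t=\alpha+\beta'$. Statements 1 and 2 follow from (5) and (6). Finally,
$$b'\le(b+c-\alpha-\beta)_+\le(b+c-t)_+ .\qquad∎$$

**Proposition 5.** *If $c^1,\dots,c^\nu$ are sparse and $a=\sum_jc^j$, then*
$$\sum_j\Lambda(c^j)\le2u\max\{|a|/M,\ \|a\|\}.$$

*Proof.* By homogeneity, assume that the maximum is $1$. We maintain a sparse vector $b$ and a number $T$, both initially zero. To *insert* a sparse vector $c$, apply Lemma 4 and replace $(b,T)$ by $(b',T')=(b',T+t)$. A *round* consists of inserting $c^1,\dots,c^\nu$ in order. Perform $R$ rounds.

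By statement 2, $|b|+MT$ never exceeds the sum of $|c|$ over the vectors inserted so far. Since $|a|\le M$, we have $T\le j$ throughout round $j$.

By statement 3, inserting $c$ gives
$$b'_i+T'\le\max\{b_i+T+c_i,\ T'\}.\tag{7}$$

We claim that $\|b\|+T\le j+1$ after $j$ rounds. This holds for $j=0$. By induction, $b_i+T\le j$ at the start of round $j$. During that round $T'\le j$. So by (7), $b_i+T$ is at most $j$ plus the sum of the $i$-th coordinates inserted so far in that round. That sum is at most $a_i\le1$, which proves the claim.

Summing statement 1 over all insertions and using (4), we get
$$R\sum_j\Lambda(c^j)\le\Lambda(b)+2uT\le2u(\|b\|+T)\le2u(R+1).$$
Divide by $R$ and let $R\to\infty$. ∎

*Proof of Theorem 3.* For sparse $c$, consider the vector
$$\Big(\frac{2u|c|}M-\Lambda(c),\ \ 2uc_1-\Lambda(c),\ \dots,\ 2uc_q-\Lambda(c)\Big)\in\mathbb R^{q+1}.$$
Finite sums of such vectors form a convex cone. By Proposition 5, this cone misses the open negative orthant. A separating hyperplane gives $\theta_0,\dots,\theta_q\ge0$, with sum $1$, such that
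$$\Lambda(c)\le2u\Big(\frac{\theta_0|c|}M+\sum_{i\ge1}\theta_ic_i\Big)\qquad\text{for all sparse }c.$$

Put $\tau=1-2u\theta_0/M$ and $\omega_i'=\tau-2u\theta_i$. Then $\frac{n+1}M\le\tau\le1$, and $e(c)\ge\omega'\cdot c$ for sparse $c$. Moreover,
$$\sum_i(\tau-\omega'_i)=2u(1-\theta_0)=M\tau-(n+1).$$

Finally set $\omega_i=\max(\omega_i',0)$. Given a sparse $c$, let $\tilde c$ be obtained by setting $c_i=0$ whenever $\omega'_i<0$. Then $e(c)\ge e(\tilde c)\ge\omega'\cdot\tilde c=\omega\cdot c$. ∎

### Passing to Hilbert weights

Let $H=H_W(s)$ be the dimension of the degree $s$ part of the homogeneous coordinate ring of $W$. The Hilbert weight is
$$w_s(c)=\max\sum_{j=1}^H\alpha_j\cdot c,$$
where the maximum is over all monomial bases $y^{\alpha_1},\dots,y^{\alpha_H}$ of that part. Evertse and Ferretti [EF, Theorem 4.1] proved that, for $s>D$ and $c\ge0$,
$$\frac{w_s(c)}{sH}\ge\frac{e(c)}{n+1}-\frac{(2n+1)D}s\|c\|.\tag{8}$$

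**Lemma 6.** *Let $0<\varepsilon\le1$, let $s\ge(2n+1)M(2M+3)D/\varepsilon$ be an integer, and put $\eta=(2n+1)(n+1)D/s$.*

*(i) If $c\ge0$, $\kappa\ge0$ and $(c-\kappa)_+$ is sparse, then*
$$\sum_i(\omega_i-\eta)c_i\le\frac{n+1}{sH}w_s(c)+q\kappa .$$

*(ii) If $h\ge0$, all $a_i\le h$, and $\sum_i(\omega_i-\eta)a_i\le(n+1+\eta)h$, then*
$$\sum_ia_i\le(M+\varepsilon/2)h .$$

*Proof.* For (i), apply Theorem 3 and (8) to $(c-\kappa)_+$. Then use that $w_s$ is nondecreasing and that $\omega_i\le1$.

For (ii), add the inequality $\sum_i(\tau-\omega_i)a_i\le(M\tau-n-1)h$ to the hypothesis. This gives
$$(\tau-\eta)\sum_ia_i\le(M\tau+\eta)h .$$
Our choice of $s$ ensures $\eta/\tau\le\varepsilon/(2M+3)$. Hence
$$\frac{M\tau+\eta}{\tau-\eta}=M+\frac{(M+1)\eta}{\tau-\eta}\le M+\frac\varepsilon2.\qquad∎$$

When we apply (ii), additive error terms are absorbed by enlarging $h$. Theorem 3 and Lemma 6 concern only algebraic data attached to $W$, so they hold over any field that embeds in $\mathbb C$.

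## 4. Proof of Theorem A

For $v\in S$, extend $|\cdot|_v$ to $\bar k$, normalized to restrict to a standard absolute value on $\mathbb Q$. Put $n_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$. If $P$ has conjugates $P_1,\dots,P_\nu$ over $k$, then
$$m_{Y,S}(P)=\frac1\nu\sum_{j=1}^\nu\sum_{v\in S}n_v\lambda_{Y,v}(P_j),$$
where $\lambda_{Y,v}$ is a Weil function for $Y$. This quantity is unchanged when $k$ is enlarged and $S$ is replaced by the set of places above it.

For $y\in\mathbb P^{q-1}(\bar k)$ with nonzero coordinates, put
$$c_v(y)_i=\log\frac{\|y\|_v}{|y_i|_v},\qquad\|y\|_v=\max_i|y_i|_v .$$
Let $a_i(y)$ be the corresponding proximity function of the hyperplane $y_i=0$. The product formula gives $0\le a_i(y)\le h(y)$.

On any closed set satisfying $(\mathrm P_m)$, the Nullstellensatz gives a constant $\kappa$ such that
$$c_v(y)\text{ has at most }m\text{ entries greater than }\kappa\qquad(v\in S).\tag{9}$$

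We use the subspace theorem of Schmidt and Schlickewei in the following form, which follows from [BG, Theorem 7.2.2] by considering finitely many choices of bases. Let $\mathcal L$ be a finite spanning set of linear forms on $k^H$, and let $\varepsilon'>0$. Then all $x\in k^H$ outside finitely many proper subspaces satisfy
$$\sum_{v\in S}n_v\max_{\mathcal B}\sum_{L\in\mathcal B}\log\frac{\|x\|_v}{|L(x)|_v}\le(H+\varepsilon')h(x)+O(1),\tag{10}$$
where $\mathcal B$ runs over the bases contained in $\mathcal L$.

**Proposition 7.** *Let $B\subset\mathbb P^{q-1}$ be a closed set satisfying $(\mathrm P_m)$. Let $l\ge1$, $\varepsilon>0$ and $C\in\mathbb R$. The $k$-points $y$ of $B$ with nonzero coordinates and*
$$|a(y)|>(2m-l+1+\varepsilon)h(y)-C\tag{11}$$
*have Zariski closure of dimension less than $l$.*

*Proof.* We may assume $\varepsilon\le1$. Suppose the closure has a geometric component $W$ of dimension $n\ge l$. The solutions lying in $W$ are dense in it, so $W$ is defined over $k$. It satisfies $(\mathrm P_m)$. Choose $s$ and $\eta$ for $W$ as in Lemma 6.

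Let $x(y)\in k^H$ be the vector of values of a fixed monomial basis in degree $s$. On $W$, every monomial of degree $s$ is a linear form in $x$. Let $\mathcal L$ be the set of these forms. We have $h(x)\le s\,h(y)$, and $\log\|x\|_v=s\log\|y\|_v+O(1)$ for $v\in S$. Thus (10) gives, outside a proper closed subset of $W$,
$$\frac{n+1}{sH}\sum_{v\in S}n_vw_s(c_v(y))\le(n+1+\eta)h(y)+O(1).$$
By (9) and Lemma 6(i),
$$\sum_i(\omega_i-\eta)a_i(y)\le(n+1+\eta)h(y)+O(1).$$
By Lemma 6(ii),
$$|a(y)|\le(2m-n+1+\varepsilon/2)h(y)+O(1).$$
Together with (11), this bounds $h(y)$. Northcott's theorem then contradicts the density of the solutions in $W$. ∎

The next lemma replaces subschemes by divisors in one linear system. Empty $Y_i$ are allowed, with $\epsilon_\varnothing(A)=\infty$.

**Lemma 8.** *Let $Y_1,\dots,Y_q\subset X$ be in $m$-subgeneral position over a field of characteristic zero, with $q>m$. Let $A$ be ample and let $0<\gamma_i<\epsilon_{Y_i}(A)$ be rational. For some $N\ge1$ there are nonzero sections*
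$$\sigma_i\in H^0\big(X,\mathcal O(NA)\otimes\mathcal I_{Y_i}^{N\gamma_i}\big)\subset H^0(X,\mathcal O(NA)),$$
*no $m+1$ of which have a common zero as sections of $\mathcal O(NA)$.*

*Proof.* On the blow-up along $Y_i$, the class $\pi^*A-\gamma E$ is ample for small $\gamma>0$ and nef for some $\gamma>\gamma_i$. So it is ample for $\gamma=\gamma_i$. Also $\pi_*\mathcal O(-jE)=\mathcal I_{Y_i}^j$ for large $j$ [La, Lemma 5.4.24]. Hence, for $N$ large and divisible, the $i$-th linear system in the statement has no base points outside $Y_i$.

Fix $I$ with $|I|=m+1$, and stratify $X$ according to the set $J=\{i\in I:x\in Y_i\}$. The stratum belonging to $J$ has dimension at most $m-|J|<|I\setminus J|$. The systems indexed by $I\setminus J$ have no base points on it, so their general members have no common zero on it.

There are finitely many pairs $(I,J)$, and the ground field is infinite. So a general choice of the $\sigma_i$ works. ∎

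These sections define a finite morphism $\varphi=(\sigma_1:\dots:\sigma_q)$ whose image satisfies $(\mathrm P_m)$. Functoriality of heights and Weil functions gives
$$h(\varphi(P))=Nh_A(P)+O(1),\qquad c_v(\varphi(P))_i\ge N\gamma_i\lambda_{Y_i,v}(P)-O(1).\tag{12}$$

*Proof of Theorem A.* Let $\Sigma$ be the set of points outside $\bigcup Y_i$, of degree at most $\delta$, that violate the inequality. Suppose its closure has a component $X'$ of dimension at least $l$.

Choose positive rational numbers $\gamma_i<\epsilon_{Y_i}(A)$, close enough to the Seshadri constants that
$$\sum_i\gamma_im_{Y_i,S}(P)>(2\delta m-l+1+\varepsilon/2)h_A(P)-O(1)\qquad(P\in\Sigma).$$

Enlarge $k$ so that $X'$ is defined over it, and replace $X$, $Y_i$, $\Sigma$ by their intersections with $X'$. Subgeneral position is preserved. Seshadri constants do not decrease, because nef classes restrict to nef classes on the strict transform of $X'$. Now $\Sigma$ is dense in $X$.

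Append empty subschemes so that $q>\delta m$, and apply Lemma 8. After passing to a dense subset, we may assume that all $P\in\Sigma$ have the same degree $\nu\le\delta$ and that no $\sigma_i$ vanishes on them. By (12),
$$|a(\varphi(P))|>(2\delta m-l+1+\varepsilon/2)\,h(\varphi(P))-O(1).\tag{13}$$

Define $\psi:X^\nu\to\mathbb P^{q-1}$ by
$$\psi(P_1,\dots,P_\nu)=\Big(\prod_j\sigma_1(P_j):\dots:\prod_j\sigma_q(P_j)\Big).$$
At most $\nu m\le\delta m<q$ of these coordinates vanish at any point. So $\psi$ is a morphism, and its image satisfies $(\mathrm P_{\delta m})$. It is finite because $\psi^*\mathcal O(1)$ is ample.

For $P\in\Sigma$ with conjugates $P_1=P,\dots,P_\nu$, the point $z=\psi(P_1,\dots,P_\nu)$ is $k$-rational. Choose coordinate vectors $y^j$ for $\varphi(P_j)$, and take $z_i=\prod_jy^j_i$. At every place we have $\|z\|\le\prod_j\|y^j\|$. Hence
$$h(z)\le\nu\,h(\varphi(P)).$$

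For $v\in S$, (9) and $q>\nu m$ give an index $i$ with $c_v(y^j)_i\le\kappa$ for all $j$. Therefore $\log\|z\|_v\ge\sum_j\log\|y^j\|_v-\nu\kappa$. It follows that
$$a_i(z)\ge\nu\,a_i(\varphi(P))-O(1)\qquad\text{for every }i.$$

By (13), the points $z$ satisfy (11) with $\delta m$ and $\varepsilon/2$ in place of $m$ and $\varepsilon$. By Proposition 7, they lie in a closed set $B'$ of dimension less than $l$. Then $\Sigma\subset\operatorname{pr}_1(\psi^{-1}B')$, which is also closed of dimension less than $l$. This contradicts the density of $\Sigma$. ∎

## 5. Proofs of Theorems B and C

We use the general form of Cartan's theorem [R1, Theorem 2.3]. Let $G:\mathbb C\to\mathbb P^{H-1}$ be linearly nondegenerate, and let $\operatorname{Wr}$ be the Wronskian of a reduced representation. For any finite spanning set $\mathcal L$ of linear forms and any $\varepsilon'>0$,
$$\Big\|\quad\int_0^{2\pi}\max_{\mathcal B}\sum_{L\in\mathcal B}\log\frac{\|G\|\,\|L\|}{|L(G)|}(re^{i\theta})\frac{d\theta}{2\pi}+N_{\operatorname{Wr}}(r)\le(H+\varepsilon')T_G(r).\tag{14}$$

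We also use the Ru–Stoll version for moving targets; see [R4] or [Q1, Theorem 4.2]. It states that (14) holds without the Wronskian term when the coefficients of the forms lie in a field $K\supset\mathbb C$ of functions small with respect to $G$, provided the components of $G$ are linearly independent over $K$.

*Proof of Theorem B.* First let $g=(g_1,\dots,g_q)$ be a reduced representation of a holomorphic curve, with no $g_i\equiv0$. Suppose the Zariski closure $W$ of its image has dimension $n$ and satisfies $(\mathrm P_m)$. Choose $s$ and $\eta$ as in Lemma 6.

Let $G$ be the vector of values at $g$ of a monomial basis in degree $s$, and let $\mathcal L$ be as in Proposition 7. Then $G$ is reduced and linearly nondegenerate, and $\log\|G\|=s\log\|g\|+O(1)$. Put
$$c(z)_i=\log\frac{\|g(z)\|}{|g_i(z)|},\qquad b(z)_i=\big(\operatorname{ord}_zg_i-(H-1)\big)_+,$$
using the maximum norm. By $(\mathrm P_m)$, both $b(z)$ and $(c(z)-\kappa)_+$ are sparse, for a suitable constant $\kappa$.

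The integrand in (14) equals $w_s(c(z))+O(1)$. Any monomial basis $(y^{\alpha_j})$ gives the same Wronskian up to a nonzero constant, so
$$\operatorname{ord}_z\operatorname{Wr}\ \ge\ \sum_j\big(\operatorname{ord}_zg^{\alpha_j}-(H-1)\big)_+\ \ge\ \sum_j\alpha_j\cdot b(z).$$
Thus $\operatorname{ord}_z\operatorname{Wr}\ge w_s(b(z))$.

Define
$$a_i(r)=\int_0^{2\pi}c(re^{i\theta})_i\,\frac{d\theta}{2\pi}+N_{g_i}(r)-N^{[H-1]}_{g_i}(r).$$
By Jensen's formula, $a_i(r)=T_g(r)-N^{[H-1]}_{g_i}(r)+O(1)$. Apply Lemma 6(i) to each $c(z)$ and each $b(z)$, and then use (14). This gives
$$\Big\|\quad\sum_i(\omega_i-\eta)a_i(r)\le(n+1+\eta)T_g(r)+O(1).$$
Since $T_g(r)\to\infty$, Lemma 6(ii) yields
$$\Big\|\quad qT_g(r)-\sum_iN_{g_i}^{[H-1]}(r)\le(M+\varepsilon)T_g(r).\tag{15}$$

For (a), we may assume $q>m$. Take $g_i=Q_i(f)^{d/d_i}$. Then $W$ is the image of $X$ under a finite morphism, with $\dim W=n$ and $D\le D_0$. We have
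$$T_g=d\,T_f+O(1),\qquad N^{[H-1]}_{g_i}\le\frac d{d_i}N^{[H-1]}_{Q_i(f)} .$$
Chardin's bound $H\le D\binom{n+s}n$ [Ch] gives $H-1\le L$. Now (a) follows from (15).

For (b), append empty subschemes so that $q>m$, and take $g=\varphi\circ f$ with $\varphi$ from Lemma 8. By (15) and the complex analogue of (12),
$$\Big\|\quad\sum_i\gamma_im_f(r,Y_i)\le(M+\varepsilon)T_{f,A}(r)+O(1).$$
Since $\varepsilon$ is arbitrary and each $\gamma_i$ may be taken arbitrarily close to $\epsilon_{Y_i}(A)$, this proves (b). ∎

*Proof of Theorem C.* We may assume $\varepsilon\le1$. Let $K$ be the algebraic closure of $K_0$ inside the field of meromorphic functions on $\mathbb C$. Its elements are small with respect to $f$, being algebraic over small functions. The coordinate ratios of $f$ are not all small, so $n_f\ge1$.

Regard $f$ as a point of $\mathbb P^N$ over the field of meromorphic functions, and let $V\subset X_K$ be its Zariski closure over $K$. Then $\dim V=n_f$. Since $K$ is algebraically closed in $K(f)$, the variety $V$ is geometrically integral.

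Put $d=\operatorname{lcm}(d_i)$. By elimination theory, no $m+1$ of the $Q_i$ have a common zero on $X_{\bar K}$. So the forms $Q_i^{d/d_i}$ map $V$ finitely onto a variety $W$ over $K$ that has dimension $n_f$ and satisfies $(\mathrm P_m)$. The field $K$ has the cardinality of the continuum, so it embeds abstractly in $\mathbb C$. Hence Lemma 6 applies to $W$.

Put $g_i=Q_i(f)^{d/d_i}$. Define $c(z)$, $G$ and $\mathcal L$ as above, using monomial bases over $K$. The components of $G$ are linearly independent over $K$.

For each $I$ with $|I|=m+1$, the Nullstellensatz gives identities
$$f_j^R=\sum_{i\in I}B_{ij}(f)\,g_i\qquad(0\le j\le N),$$
with forms $B_{ij}$ over $K$ of degree $R-d$. Also, each $g_i^s$ is a $K$-linear combination of the components of $G$. These identities involve only finitely many small functions. They provide a function $\kappa(z)\ge0$, with circle means $o(T_f(r))$, such that $(c(z)-\kappa(z))_+$ is sparse and
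$$\big|\log\|g\|-d\log\|f\|\big|\le\kappa,\qquad\big|\log\|G\|-s\log\|g\|\big|\le\kappa .$$
They also bound the counting functions of the poles and common zeros of $g$ and $G$ by $o(T_f)$. Hence $T_G=sd\,T_f+o(T_f)$, and the circle mean of $c(z)_i$ is
$$a_i(r)=d\,T_f(r)-\frac d{d_i}N_{Q_i(f)}(r)+o(T_f(r)).$$

The moving version of (14) and Lemma 6(i) give
$$\Big\|\quad\sum_i(\omega_i-\eta)a_i(r)\le(n_f+1+\eta)\,d\,T_f(r)+o(T_f(r)).$$
Lemma 6(ii) now gives $\sum_ia_i(r)\le(2m-n_f+1+\varepsilon)\,d\,T_f(r)$ outside a set of finite measure. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 6. Sharpness

**(a) The case $\delta=1$.** The constant $2m-l+1$ is known to be optimal for hyperplanes in $m$-subgeneral position in $\mathbb P^l$; see [RW] and [HL, §1]. Extend such hyperplanes generically to $\mathbb P^n\supset\mathbb P^l$. They remain in $m$-subgeneral position. So Theorem A is optimal for $\delta=1$ and all $l\le n\le m$.

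**(b) The case $l=1$.** Choose $2\delta$ distinct rational points $\alpha_1,\dots,\alpha_\delta,\beta_1,\dots,\beta_\delta$ on a line in $\mathbb P^n_{\mathbb Q}$. Take $m$ general hyperplanes through each point. These $2\delta m$ hyperplanes $H_i$ are in $m$-subgeneral position.

Let $S=\{2,\infty\}$, and put $g(x)=\prod_j(x-\alpha_j)/(x-\beta_j)$ in an affine coordinate on the line. The infinitely many points $P$ with $g(P)\in\{2,4,8,\dots\}$ have degree at most $\delta$. They satisfy
$$\sum_im_{H_i,S}(P)=2m\,h(g(P))+O(1)=2\delta m\,h(P)+O(1).$$
So the constant $2\delta m$ cannot be lowered.

**(c) The targets cannot depend on the place.** Let $S=\{p_0,\dots,p_n\}$ consist of distinct primes. At $p_j$, use the coordinate hyperplanes of $\mathbb P^n$, with $x_j=0$ repeated $m-n+1$ times. Each of these families is in $m$-subgeneral position.

Consider the points $(p_0^{t_0}:\dots:p_n^{t_n})$ with $\min_j t_j\log p_j\ge(1-\varepsilon)\max_j t_j\log p_j$. They are Zariski dense, and their total proximity is at least
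$$(1-\varepsilon)(m-n+1)(n+1)\,h .$$
So Quang's constant is optimal for place-dependent targets. For $n=2$ and $m\ge4$, it exceeds $2m$.
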